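\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\oo}{\omega}
\newcommand{\va}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\keywords{Ginzburg-Landau equations, mean field limit, vortex sheets, interior weak solutions, concentration-cancellation}

\begin{document}
\title{Vortex sheets and the Ginzburg-Landau mean field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Ginzburg-Landau heat flow in a bounded planar domain, with Dirichlet data of degree $N$. In the whole dilute range $1\ll N\ll|\log\e|$ we prove that the vorticity converges, along subsequences, to an interior weak solution of the Chapman-Rubinstein-Schatzman-E equation. The initial vorticity may be any probability measure, and the energy is prescribed only to leading order. For vortex sheets of finite energy the result extends to complex coefficients, and it produces weak solutions of the Euler equations when the damping vanishes.
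\end{abstract}

\maketitle

How a large cloud of quantized vortices moves is one of the main open questions about Ginzburg-Landau dynamics. Let $\e$ be the size of a vortex core and $N$ the number of vortices. For fixed $N$ the limit $\e\to0$ is well understood \cite{Lin,JSo98,KMMS}. For diverging $N$, Chapman, Rubinstein and Schatzman \cite{CRS} and E \cite{E} predicted a nonlocal transport equation for the density of vortices. The prediction has been justified in two situations. Kurzke and Spirn \cite{KS} allow irregular densities, but they follow the vortices one by one, and this requires $N\leq(\log\log|\log\e|)^{1/4}$ and carefully prepared data. The corresponding result for the Gross-Pitaevskii equation, due to Jerrard and Spirn \cite{JSp}, requires $N\ll(\log|\log\e|)^{1/2}$. Serfaty \cite{Se} reached the range $1\ll N\ll|\log\e|$ for the heat flow in the whole plane, see also \cite{DS}. Her modulated energy method needs a regular limiting solution, and initial data whose energy matches it up to $o(N^2)$. Convergence without such assumptions is posed as an open problem in \cite{Se}.

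In this paper we remove the regularity assumption in the whole range $1\ll N\ll|\log\e|$, for the Dirichlet problem considered in \cite{KS}. For the heat flow we also replace the preparation of the data by a bound on the leading term of the energy (Theorem \ref{main}). An explicit example shows that vortex sheets do persist in the limit (Proposition \ref{example}). Our starting point is the work of Constantin, Lopes Filho, Nussenzveig Lopes and Vicol \cite{CLNV} on the inviscid limit. They localize the Delort-Schochet argument \cite{De,Sc} with a cutoff, so that only interior non-concentration of vorticity is needed and the boundary layer is never estimated. We adopt this point of view at the boundary, where vortices may pile up, and also at the vortex cores, which carry almost all of the energy.

Let $\Omega\subset\R^2$ be bounded, smooth and simply connected, and let $g:\partial\Omega\to\mathbb S^1$ be a smooth map of degree one. Write $L=|\log\e|$ and let $N=N_\e$ be a positive integer. Given $\alpha_\e>0$ and $\beta_\e\geq0$ with $\alpha_\e^2+\beta_\e^2=1$, consider
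\begin{equation}\label{GL}
\left\{
\begin{array}{ll}
2N\left(\dfrac{\alpha_\e}{L}-i\beta_\e\right)\partial_tu=\Delta u+\dfrac1{\e^2}(1-|u|^2)u, & \text{ in }(0,\infty)\times\Omega,\\[2mm]
u=g^N, & \text{ on }(0,\infty)\times\partial\Omega,\\
u=u^0_\e, & \text{ at }\{0\}\times\Omega,
\end{array}
\right.
\end{equation}
where $u_\e^0\in H^1(\Omega;\mathbb C)$ has trace $g^N$. This semilinear parabolic problem has a unique global solution $u=u_\e$, which is smooth for $t>0$. We use the notation $\la a,b\ra=\mathrm{Re}(\bar ab)$, $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The energy density, the energy, the current and the normalized vorticity are
\[
e=\frac{|\nabla u|^2}2+\frac{(1-|u|^2)^2}{4\e^2},\qquad E(t)=\int_\Omega e\,dx,\qquad j=\la iu,\nabla u\ra,\qquad \oo_\e=\frac{\curl j}{2\pi N}.
\]
We extend $\oo_\e$ by zero outside $\Omega$. Its integral equals one.

If $(\alpha_\e,\beta_\e)\to(\alpha,\beta)$, the expected limit is
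\begin{equation}\label{MF}
\partial_t\oo+\dv\big((\beta v-\alpha v^\perp)\,\oo\big)=0,\qquad \dv v=0,\qquad\curl v=2\pi\oo,
\end{equation}
with tangential trace $v\cdot\tau=\la ig,\partial_\tau g\ra$ on $\partial\Omega$. For $\beta=0$ this is the Chapman-Rubinstein-Schatzman-E equation. For $\alpha=0$ it is the vorticity form of the incompressible Euler equations.

Let $K(x)=x^\perp/|x|^2$. For $y\in\Omega$, let $K_\Omega(\cdot,y)$ be the divergence free field with curl $2\pi\delta_y$ and with the tangential trace above. It is given by the Neumann Green's function, so that
\[
K_\Omega(x,y)=K(x-y)+k(x,y),
\]
where $k$ is smooth on $\Omega\times\overline\Omega$ and harmonic in $x$. We fix a smooth extension of $k$ to $\Omega\times\R^2$. The velocity generated by a probability measure $\oo$ on $\overline\Omega$ is $K_\Omega[\oo]=\int K_\Omega(\cdot,y)\,d\oo(y)$. For a vector field $X\in C^1_c(\Omega)$ we introduce the bounded kernel
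\[
H_X(x,y)=-\frac{(X(x)-X(y))\cdot(x-y)}{2|x-y|^2}\quad\text{if }x\neq y,\qquad H_X(x,x)=-\frac{\dv X(x)}4,
\]
and we set
\[
\F(X;\oo)=\iint\big(H_X(x,y)+X(x)\cdot k(x,y)^\perp\big)\,d\oo(x)\,d\oo(y).
\]
When $\oo$ has a bounded density and $v=K_\Omega[\oo]$, symmetrization gives $\F(X;\oo)=\int X\cdot v^\perp\,d\oo$. The following notion is modeled on \cite[Definition 2]{CLNV}.

\begin{definition}\label{weak}
A measurable family $(\oo_t)_{t\geq0}$ of probability measures on $\overline\Omega$ is an {\em interior weak solution} of \eqref{MF} with initial datum $\oo_0$ if:
\begin{itemize}
\item $t\mapsto\int\va\,d\oo_t$ is continuous on $[0,\infty)$ for each $\va\in C_c(\Omega)$;
\item $\oo_t$ has no atoms in $\Omega$ for a.e. $t$;
\item for each $\va\in C_c^\infty((0,\infty)\times\Omega)$, with $X_\va=\beta\nabla^\perp\va-\alpha\nabla\va$,
\begin{equation}\label{wk}
\int_0^\infty\!\!\int\partial_t\va\,d\oo_t\,dt+\int_0^\infty\F(X_\va;\oo_t)\,dt=0.
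\end{equation}
\end{itemize}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $\e\to0$ along a sequence for which $N\to\infty$, $N/L\to0$, $(\alpha_\e,\beta_\e)\to(\alpha,\beta)$ and $\oo_\e(0)\to\oo_0$ in $\mathcal D'(\R^2)$. Assume one of the following:
\begin{enumerate}
\item[(A)] $\beta_\e=0$ and $E(0)\leq\pi NL+o(NL)$;
\item[(B)] $\log(1/\alpha_\e)=o(L)$ and $E(0)\leq\pi NL+O(N^2)$.
\end{enumerate}
Then there are a subsequence and an interior weak solution $(\oo_t)$ of \eqref{MF}, with initial datum $\oo_0$, such that
\[
\oo_\e(t)\to\oo_t\ \text{ in }\mathcal D'(\Omega)\text{ for every }t\geq0,\qquad
\frac jN\to v=K_\Omega[\oo_t]\ \text{ in }\mathcal D'((0,\infty)\times\Omega).
\]
Under Assumption (B) we have $v\in L^\infty(0,\infty;L^2(\Omega))$. If in addition $\alpha=0$, then $v$ is a weak solution of the incompressible Euler equations in $(0,\infty)\times\Omega$.
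\end{theorem}

\begin{remark}
The quantity $\pi NL$ is the leading term of the least energy compatible with the boundary condition. Neither assumption ties the energy to $\oo_0$, or restricts the positions of individual vortices. For a smooth density $\oo_0$, data satisfying (B) are given by the usual construction, see \cite[Section 7.3]{SS07}. By a diagonal argument, (B) then allows any compactly supported probability measure in $H^{-1}(\Omega)$, and (A) allows any probability measure, including Dirac masses.
\end{remark}

\begin{remark}
The range $N\ll L$ is the natural one: it is shown in \cite{Se} that the heat flow has a different, compressible, limit when $N$ is comparable to $L$. For complex coefficients the result of \cite{Se} needs $N\gg\log L$, which is not required here. Assumption (B) allows the damping to be as small as any negative power of $L$, and in that case the limits are Euler flows with vortex sheet data.
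\end{remark}

\begin{remark}
Several questions remain open. The energy bound forces almost all vortices to have degree $+1$, so vorticity of both signs is not treated. We also do not treat Neumann conditions, under which vortices leave the domain, or the undamped case $\alpha_\e=0$. As in \cite{CLNV}, nothing is asserted about the dynamics on the boundary: mass that reaches $\partial\Omega$ contributes to $v$, but \eqref{wk} does not prescribe its motion. Weak solutions of \eqref{MF} need not be unique, which is why we pass to a subsequence.
\end{remark}

\begin{remark}
Besides \cite{CLNV}, the proof borrows the following ideas. Deforming test fields so that they do not see a small bad set is the concentration-cancellation method of DiPerna and Majda \cite{DM}. Sandier and Serfaty \cite{SS03} used concentration-cancellation to obtain the stationary analogue of Theorem \ref{main}, and Kortum \cite{Ko} applied it at fixed times to an evolution problem for liquid crystals. The covering of the cores goes back to \cite{BBH}, defects carried by the diagonal were studied in \cite{Sc,Po}, and the balance laws \eqref{laws} are those used for fixed $N$ in \cite{Lin,JSo98,KMMS}.
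\end{remark}

Before the proof we fix some notation, recall two known results, and state two lemmas.

Constants $C$ do not depend on $\e$ or $t$. We write $O_*(a)$ for a quantity bounded by $C(L/\alpha_\e)^na$, for some fixed $n$. Set
\[
\lambda=\e^{c_\e},\qquad c_\e=N^{-1/2}+\big(L^{-1}\log(L/\alpha_\e)\big)^{1/2}.
\]
Then, for every fixed $a>0$,
\begin{equation}\label{lambda}
O_*(\lambda^a)\to0,\qquad O_*(\e\lambda^{-a})\to0,\qquad\frac{\log(1/\lambda)}L\to0,\qquad\frac{N\log(1/\lambda)}L\to\infty.
\end{equation}
Let $r=\lambda^{11}$. We denote by $h^r$ the convolution in space of a function $h$ with $\eta_r=r^{-2}\eta(\cdot/r)$, where $\eta\geq0$ is a radial mollifier supported in the unit disk. We extend $g$ to a smooth $\mathbb S^1$-valued map on a collar $\overline{\Omega'}\setminus\Omega$, where $\Omega\subset\subset\Omega'$, and we put $u=g^N$ there. This adds $O(N^2)$ to the energy and creates no vorticity.

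The first result we use combines the vortex ball construction \cite{Je,Sa} with the Jacobian estimate \cite{JSo02}, in the form of \cite[Theorems 4.1 and 6.1]{SS07}. Let $U\subset\R^2$ be open, let $U_\e$ be the set of points of $U$ at distance more than $\e$ from $\partial U$, and suppose that $E_U=\int_Ue\leq\e^{-1/10}$. For small $\e$ and any $\delta\in[\e^{2/5},1)$, there are finitely many disjoint closed disks $B_i$, whose radii add up to $\delta$, which cover $\{x\in U_\e:||u|-1|\geq1/2\}$ and have the following properties. Let $a_i$ be the center of $B_i$. Let $d_i$ be the degree of $u$ on $\partial B_i$ if $B_i\subset U_\e$, and zero otherwise. Then $D=\sum|d_i|\leq CE_U/L$,
\begin{equation}\label{balls}
\int_{U\cap\bigcup B_i}e\geq\pi D\Big(\log\frac\delta{D\e}-C\Big)\quad\text{if }D\neq0,
\end{equation}
and, for Lipschitz functions $\zeta$ that vanish on $\partial U$,
\begin{equation}\label{jac}
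\Big|\int_U\zeta\curl j-2\pi\sum_id_i\zeta(a_i)\Big|\leq C\delta(1+E_U)\|\zeta\|_{W^{1,\infty}}.
\end{equation}

The second is the product estimate \cite[Theorem 1]{SS04}, which we need only when $\alpha>0$ under Assumption (B). Let $\partial_0=\partial_t$, and suppose that $\int_0^T\!\int_\Omega(|\partial_tu|^2+e)\leq CNL$. Then, along a subsequence and for $a,b\in\{0,1,2\}$,
\[
\frac{\la\partial_au,\partial_bu\ra}{\pi NL}\to Q_{ab},\qquad\frac{\la i\partial_au,\partial_bu\ra}{\pi N}\to J_{ab}\qquad\text{in }\mathcal D'((0,T)\times\Omega).
\]
The limits are measures, and
\begin{equation}\label{product}
2|J(Y,Z)|\leq Q(Y,Y)+Q(Z,Z)\qquad\text{for all }Y,Z\in\R^3.
\end{equation}

The first lemma collects the consequences of the energy bound. Part (c) plays the role of the decay of the vorticity maximal function in \cite{CLNV}, but it holds only at the vanishing scale $\lambda$. We write $m_\e=e/(\pi NL)$.

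\begin{lemma}\label{energy}
Under the hypotheses of Theorem \ref{main}, the following hold uniformly in $t\geq0$.
\begin{enumerate}
\item[(a)] The dissipation $\frac{2N\alpha_\e}L\int_0^\infty\|\partial_tu\|_{L^2}^2\,dt$ is $o(NL)$. Under (B) it is $O(N^2)$.
\item[(b)] $\|\oo_\e^r\|_{L^1}=1+o(1)$. For $\zeta\in C^1_c(\R^2)$ we have $|\int\zeta\oo_\e|\leq C\|\zeta\|_{C^1}$ and $\int_\Omega\zeta(m_\e-\oo_\e)\to0$.
\item[(c)] $\sup_x\int_{B(x;\lambda)}|\oo^r_\e|\to0$.
\item[(d)] Under (B), $|\int\zeta\oo_\e|\leq C\|\nabla\zeta\|_{L^2}+CN^{-1}\|\nabla\zeta\|_{L^\infty}$ for all $\zeta\in C^\infty_c(\Omega')$.
\end{enumerate}
\end{lemma}

The second lemma is the heart of the matter. It concerns the stress tensor
\[
S_{kl}=\la\partial_ku,\partial_lu\ra-e\,\delta_{kl}.
\]
The a priori bound on $S$ is of order $NL$, and we have to identify its divergence at the much lower order $N^2$.

\begin{lemma}\label{stress}
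Under the hypotheses of Theorem \ref{main}, for each vector field $X\in C_c^\infty([0,\infty)\times\Omega)$,
\[
\int_0^\infty\Big|\frac1{2\pi N^2}\int_\Omega\nabla X:S\,dx+\F(X;\oo_\e^r)\Big|\,dt\to0.
\]
Moreover, $j/N-K_\Omega[\oo_\e]\to0$ in $\mathcal D'((0,\infty)\times\Omega)$.
\end{lemma}

Both lemmas are proved after the theorem.

\begin{proof}[Proof of Theorem \ref{main}]
We first express the motion of the vorticity in terms of the stress. We then pass to the limit, up to an error carried by the atoms of $\oo_t$, and finally we show that there are no atoms.

Let $f$ be the right-hand side of the equation in \eqref{GL}. Direct computation gives
\begin{equation}\label{ids}
\begin{gathered}
\dv S=\la f,\nabla u\ra,\qquad \dv j=\la iu,f\ra,\\
\partial_te=\dv\la\partial_tu,\nabla u\ra-\la f,\partial_tu\ra,\qquad\partial_tj=2\la i\partial_tu,\nabla u\ra+\nabla\la iu,\partial_tu\ra.
\end{gathered}
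\end{equation}
Introduce the fluxes
\[
q_\e=-\frac{\la\partial_tu,\nabla u\ra}{\pi NL},\qquad p_\e=\frac{\la i\partial_tu,\nabla u\ra^\perp}{\pi N}.
\]
From \eqref{GL} and \eqref{ids} we obtain
\begin{equation}\label{laws}
\partial_tm_\e+\dv q_\e=-\frac{2\alpha_\e|\partial_tu|^2}{\pi L^2},\qquad\partial_t\oo_\e+\dv p_\e=0,\qquad\frac{\dv S}{2\pi N^2}=-\alpha_\e q_\e+\beta_\e p_\e^\perp.
\end{equation}
By Lemma \ref{energy}(a), the right-hand side of the first equation tends to zero in $L^1((0,\infty)\times\Omega)$. Under (B), the same lemma and the Cauchy-Schwarz inequality give
\begin{equation}\label{qbound}
\|q_\e\|_{L^2(0,\infty;L^1(\Omega))}\leq C\alpha_\e^{-1/2}.
\end{equation}

By Lemma \ref{energy}(b), the negative part of $\oo^r_\e$ tends to zero in $L^1$, and $\oo_\e^r-\oo_\e\to0$ when tested against $C^2$ functions. Hence, along a subsequence, $\oo_\e^r$ converges weak-$\ast$ in $L^\infty(0,\infty;\mathcal{BM}(\R^2))$ to a family $(\oo_t)$ of probability measures on $\overline\Omega$. The functions $\oo_\e$ and $m_\e$ have the same limit, and $j/N\to K_\Omega[\oo_t]$ by Lemma \ref{stress}.

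We claim that $t\mapsto\int\va\,\oo_\e(t)$ is asymptotically equicontinuous for $\va\in C^\infty_c(\Omega)$, and that
\begin{equation}\label{motion}
\int_0^\infty\!\!\int\partial_t\va\,d\oo_t\,dt=\lim_{\e\to0}\frac1{2\pi N^2}\int_0^\infty\!\!\int_\Omega\nabla X_\va:S\,dx\,dt\qquad\text{for }\va\in C_c^\infty((0,\infty)\times\Omega).
\end{equation}
There are three cases. We note beforehand that $|\F(X;\oo^r_\e)|\leq C\|X\|_{C^1}$ for $X$ supported in a fixed compact set.

Suppose first that (A) holds. Then $X_\va=-\nabla\va$, and the third equation in \eqref{laws} gives
\[
\int\nabla\va\cdot q_\e=-\frac1{2\pi N^2}\int\nabla X_\va:S.
\]
The first equation now yields \eqref{motion}. Together with Lemmas \ref{energy}(b) and \ref{stress}, it also yields
\begin{equation}\label{lip}
\Big|\int\va\,(\oo_\e(t)-\oo_\e(s))\Big|\leq C\|\va\|_{C^2}|t-s|+o(1)
\end{equation}
for $\va\in C^\infty_c(\Omega)$, locally uniformly in $s,t\geq0$. Here $C$ depends only on a compact set containing $\supp\va$.

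Suppose next that (B) holds and $\alpha=0$, so that $\beta_\e\to1$. Then
\[
\beta_\e\int\nabla\va\cdot p_\e=-\frac1{2\pi N^2}\int\nabla\nabla^\perp\va:S+\alpha_\e\int\nabla^\perp\va\cdot q_\e.
\]
By \eqref{qbound} the last term tends to zero in $L^2(0,\infty)$. The second equation in \eqref{laws} and Lemma \ref{stress} give \eqref{motion} and \eqref{lip}.

Suppose finally that (B) holds and $\alpha>0$. Equicontinuity follows from \eqref{qbound}, the first equation in \eqref{laws} and Lemma \ref{energy}(b). The product estimate applies, so along a subsequence $q_\e\to q$ and $p_\e\to p$, where
\[
q=-(Q_{01},Q_{02}),\qquad p=(-J_{02},J_{01}).
\]
Since $J_{12}=\oo$ and $|\nabla u|^2\leq2e$, we have $Q_{11}+Q_{22}\leq2\oo=2J_{12}$. Taking $Y=(s,1,0)$ and $Z=(0,0,1)$ in \eqref{product}, we find
\[
0\leq2s(Q_{01}-J_{02})+s^2Q_{00}\qquad\text{for all }s\in\R.
\]
Hence $Q_{01}=J_{02}$. The choice $Y=(0,1,0)$, $Z=(s,0,1)$ gives $Q_{02}=-J_{01}$. Thus $q=p$. Since $X_\va\cdot(-\alpha p+\beta p^\perp)=\nabla\va\cdot p$, the last two equations in \eqref{laws} show that both sides of \eqref{motion} equal $-\iint\nabla\va\cdot p$. This proves the claim.

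By the Arzel\`a-Ascoli theorem, and after modifying $(\oo_t)$ on a null set of times, the restriction of $\oo_t$ to $\Omega$ is weakly continuous on $[0,\infty)$, and $\oo_\e(t)\to\oo_t$ in $\mathcal D'(\Omega)$ for every $t\geq0$. Consequently both $\oo^r_\e(t)$ and $|\oo^r_\e(t)|$ converge to $\oo_t$ against functions in $C_c(\Omega)$.

We now pass to the limit in $\F$, following \cite{CLNV}. Fix $X\in C_c^\infty((0,\infty)\times\Omega)$, and let $\chi\in C_c^\infty(\Omega;[0,1])$ equal one near the spatial support of $X$. Then
\[
\F(X;\oo_\e^r)=\iint H_X(x,y)\,\chi(x)\chi(y)\,\oo_\e^r(x)\oo_\e^r(y)+\iint\Gamma(t,x,y)\,\oo_\e^r(x)\oo_\e^r(y)\equiv A_\e(t)+B_\e(t),
\]
where
\[
\Gamma=2H_X(x,y)\chi(x)(1-\chi(y))+X(x)\cdot k(x,y)^\perp.
\]
Let $A(t)$ and $B(t)$ be the same expressions with $\oo_t$ in place of $\oo^r_\e$.

The kernel $\Gamma$ is smooth, and compactly supported in $\Omega$ with respect to $x$. So $\int\Gamma\,\oo^r_\e(t,x)\,dx$ converges to $\int\Gamma\,d\oo_t(x)$ for every $t$, boundedly and locally uniformly in $y$. The remaining factor $\oo^r_\e(t,y)$ converges weak-$\ast$. Therefore $\int B_\e\,dt\to\int B\,dt$. No compactness in time is needed near the boundary.

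To treat $A_\e$, let $(\nabla X)^\circ$ denote the symmetric traceless part of $\nabla X$. Let $\varrho_\sigma(x,y)$ be a continuous cutoff with values in $[0,1]$, equal to one for $|x-y|\leq\sigma/2$ and to zero for $|x-y|\geq\sigma$. Put $H''=(H_X+\frac14\dv X(x))\varrho_\sigma$. Then $H_X-H''$ is continuous, and Taylor's formula gives $|H''|\leq(|(\nabla X)^\circ(x)|+C\sigma)\varrho_\sigma$. Letting $\e\to0$ and then $\sigma\to0$, we obtain
\begin{equation}\label{diag}
\limsup_{\e\to0}|A_\e(t)-A(t)|\leq2\sum_{x\in\Omega}\oo_t(\{x\})^2\,|(\nabla X)^\circ(t,x)|.
\end{equation}
All these quantities are bounded in $t$. Combining \eqref{motion}, Lemma \ref{stress}, \eqref{diag} and Fatou's lemma, we arrive at
\begin{equation}\label{defect}
\Big|\int_0^\infty\!\!\int\partial_t\va\,d\oo_t\,dt+\int_0^\infty\F(X_\va;\oo_t)\,dt\Big|\leq2\int_0^\infty\sum_{x\in\Omega}\oo_t(\{x\})^2\,|(\nabla X_\va)^\circ(t,x)|\,dt.
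\end{equation}
It remains to exclude atoms.

Under (B), Lemma \ref{energy}(d) shows that $\oo_t$ is bounded in $H^{-1}(\Omega')$ for a.e. $t$. It therefore has no atoms, and \eqref{wk} follows. Since $\oo_t$ is also bounded in the dual of $H^1(\Omega)$, the Neumann problem that defines $v$ gives $v\in L^\infty(0,\infty;L^2(\Omega))$. For a smooth divergence free field $w$ we have
\begin{equation}\label{Sigma}
\dv\Sigma(w)=w^\perp\curl w,\qquad\text{where }\Sigma(w)=w\otimes w-\tfrac12|w|^2I.
\end{equation}
Apply this to mollifications of $v$, and pass to the limit as in \eqref{diag}. The result is $2\pi\F(X;\oo_t)=-\int\nabla X:\Sigma(v)$. When $\alpha=0$, \eqref{wk} thus becomes
\[
\iint\big(\partial_t\Phi\cdot v+\nabla\Phi:v\otimes v\big)\,dx\,dt=0,\qquad\Phi=\nabla^\perp\va.
\]
This is the weak form of the Euler equations, because $\Omega$ is simply connected.

Under (A) the energy does not exclude atoms, and we use the repulsion between vortices instead. Fix $\chi\in C_c^\infty(\Omega)$, and an even function $\Psi\in C_c^\infty(\R^2)$ with $\Psi(z)=|z|^2$ near the origin. Set
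\[
\va_\sigma(t,x)=\sigma^2\chi(x)\int\Psi\Big(\frac{x-y}\sigma\Big)\chi(y)\,d\oo_t(y),\qquad I_\sigma(t)=\int\va_\sigma(t,x)\,d\oo_t(x)=O(\sigma^2).
\]
By \eqref{lip}, for fixed $\sigma$ the function $\va_\sigma$ is Lipschitz in $t$ with values in any $C^n$. After mollifying in time, we may therefore use $\va=\vartheta(t)\va_\sigma$ in \eqref{defect}, where $0\leq\vartheta\in C_c^\infty(0,\infty)$. By symmetry, $\int\partial_t\va_\sigma\,d\oo_t=I_\sigma'/2$ for a.e. $t$. So the first term in \eqref{defect} equals $\frac12\int\vartheta'I_\sigma\,dt=O(\sigma^2)$.

As $\sigma\to0$ we have $\nabla\va_\sigma=O(\sigma)$, while $\nabla^2\va_\sigma$ stays bounded and
\[
\nabla^2\va_\sigma(t,x)\to2\chi(x)^2\,\oo_t(\{x\})\,I\qquad\text{for every }(t,x).
\]
This limit has no traceless part, so the right-hand side of \eqref{defect} tends to zero by dominated convergence. In $\F(-\nabla\va_\sigma;\oo_t)$ only the diagonal survives, where the kernel equals $\Delta\va_\sigma/4$. We conclude that
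\[
\int_0^\infty\vartheta(t)\sum_{x\in\Omega}\chi(x)^2\,\oo_t(\{x\})^3\,dt=0.
\]
Hence $\oo_t$ has no atoms in $\Omega$ for a.e. $t$, and \eqref{defect} reduces to \eqref{wk}.
\end{proof}

We turn to the two lemmas.

\begin{proof}[Proof of Lemma \ref{energy}]
By \eqref{ids} and the boundary condition,
\[
E(t)+\frac{2N\alpha_\e}L\int_0^t\|\partial_tu\|^2_{L^2}\,ds=E(0).
\]
In particular $E_{\Omega'}\leq\pi NL(1+o(1))$ at all times. Apply the ball construction in $U=\Omega'$, with $\delta\leq1/N$. Disks that are not contained in $U_\e$ lie in the collar, where $|u|=1$. Hence $\sum d_i=N$ and $N\leq D\leq CN$, and \eqref{balls} gives
\begin{equation}\label{lower}
\int_{\Omega'\cap\bigcup B_i}e\geq\pi D\big(L-\log(N/\delta)-C\big).
\end{equation}
The choice $\delta=1/N$ shows that $E(t)\geq\pi NL-CN^2$. Since $N^2=o(NL)$, this proves (a).

Now take $\delta=\lambda^{40}$. By \eqref{lambda} and \eqref{lower},
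\begin{equation}\label{D}
N\leq D\leq N(1+o(1)).
\end{equation}
The bound on $\int\zeta\oo_\e$ in (b) follows from \eqref{jac}. Using $\eta_r(x-\cdot)$ as a test function in \eqref{jac}, we also get
\[
\oo_\e^r(x)=\frac1N\sum_id_i\,\eta_r(x-a_i)+O_*(\delta r^{-3})
\]
for $x$ near $\overline\Omega$. As $\delta r^{-3}=\lambda^7$ and $\int\oo^r_\e=1$, this gives $\|\oo^r_\e\|_{L^1}=1+o(1)$.

With the same $\delta$, apply \eqref{balls} and \eqref{jac} in an arbitrary open set $U\subset\Omega'$. For Lipschitz $\zeta$ supported in $U$ we find
\[
\Big|\int\zeta\oo_\e\Big|\leq(1+o(1))\|\zeta\|_{L^\infty}\int_Um_\e+o(1)\|\zeta\|_{W^{1,\infty}}.
\]
Let $\mu$ and $m$ be limits of $\oo_\e(t_\e)$ and $m_\e(t_\e)$ along any sequence of times. Then $\mu(U)\leq m(\overline U)$ for all $U$, so $\mu\leq m$. But $\mu$ is a probability measure and $m$ has mass at most one. Hence $\mu=m$, which completes the proof of (b).

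For the remaining parts we note that
\begin{equation}\label{jbound}
|j|\leq|\nabla u|+\big||u|-1\big||\nabla u|,\qquad\big\|(|u|-1)\nabla u\big\|_{L^1}=O_*(\e).
\end{equation}
To prove (c) it suffices to consider $x$ within $2\lambda$ of $\Omega$. Let
\[
\zeta(y)=\min\Big\{\log_+\frac{\lambda^{1/2}}{|y-x|},\ \frac12\log\frac1\lambda\Big\},
\]
so that $\|\nabla\zeta\|^2_{L^2}=\pi\log(1/\lambda)$ and $\|\nabla\zeta\|_{L^\infty}=1/\lambda$. By \eqref{jbound},
\[
\int\zeta\oo_\e^r=-\frac1{2\pi N}\int\nabla^\perp\zeta^r\cdot j\leq C\Big(\frac{L\log(1/\lambda)}N\Big)^{1/2}+O_*(\e/\lambda).
\]
By (b), the left-hand side is at least $\frac12\log(1/\lambda)\big(\int_{B(x;\lambda)}|\oo^r_\e|-o(1)\big)$. Now (c) follows from the last property in \eqref{lambda}.

Finally, assume (B). Let $V_n$ be the union of the disks corresponding to $\delta_n=2^{-n}/N$, for $0\leq n\leq n_*$, where $L^{-2}\leq\delta_{n_*}<2L^{-2}$. Then $|V_n|\leq\pi\delta_n^2$, and by \eqref{lower} the energy in $\Omega'\setminus V_n$ is at most $CN^2+CNn$. Each point of $V_0$ belongs to $V_{n_*}$ or to some $V_n\setminus V_{n+1}$. Therefore
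\[
\int_{\Omega'\cap V_0}|\nabla u|\leq C\sum_{n<n_*}\delta_n\big(N^2+N(n+1)\big)^{1/2}+CL^{-2}(NL)^{1/2}\leq C.
\]
In view of \eqref{jbound}, $j$ is the sum of a field of size $O(N)$ in $L^2(\Omega')$ and a field of size $O(1)$ in $L^1(\Omega')$. This proves (d).
\end{proof}

\begin{proof}[Proof of Lemma \ref{stress}]
Let $X$ be supported in $[0,T]\times\K$, with $\K\subset\Omega$ compact, and let $\K'\subset\Omega$ be a compact neighborhood of $\K$. Constants may depend on $X$. Decompose the current as
\[
j=b+\nabla\theta,\qquad\Delta\theta=\dv j,\qquad\theta|_{\partial\Omega}=0.
\]
Then $b$ is divergence free and has the same curl and tangential trace as $j$. Thus $b=NK_\Omega[\oo_\e]$. We call a time $t$ {\em good} if $\|f(t)\|_{L^2}\leq\lambda^{-1}$. We make two claims.

\begin{claim}\label{C1}
For each good $t\in(0,T]$ there is a Lipschitz field $\widetilde X$, supported in $\K'$, such that $\|\nabla\widetilde X\|_{L^\infty}\leq C$, $\|\widetilde X-X\|_{L^\infty}\leq C\lambda^3$ and
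\[
\int\nabla X:S=\int\nabla\widetilde X:\Sigma(j^r)+O_*(\lambda).
\]
\end{claim}

\begin{claim}\label{C2}
$\int_0^T\|\nabla\theta^r\|^2_{L^4(\K')}\,dt=o(N^2)$.
\end{claim}

Let us deduce the lemma. By Lemma \ref{energy}(a), $\int_0^\infty\|f\|_{L^2}^2\,dt=O_*(1)$, so the times that are not good have measure $O_*(\lambda^2)$. The integrand in the lemma is $O_*(1)$ at all times, so these times are negligible.

Let $t$ be good. Since $k$ is harmonic in $x$ and $\eta$ is radial, on $\K'$ we have
\[
\frac{b^r}N=K*\oo_\e^r+\int k(\cdot,y)\,\oo_\e(y)\,dy=K*\oo_\e^r+\int k(\cdot,y)\,\oo^r_\e(y)\,dy+O(r).
\]
The last equality uses Lemma \ref{energy}(b), which also gives $\|b^r\|_{L^{4/3}(\K')}\leq CN$. Hence
\[
\|\Sigma(j^r)-\Sigma(b^r)\|_{L^1(\K')}\leq CN\|\nabla\theta^r\|_{L^4(\K')}+C\|\nabla\theta^r\|^2_{L^4(\K')}.
\]
By Claim \ref{C2}, the time integral of the right-hand side is $o(N^2)$. Next, \eqref{Sigma} and symmetrization give
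\[
-\frac1{2\pi N^2}\int\nabla\widetilde X:\Sigma(b^r)=\int\widetilde X\cdot\frac{(b^r)^\perp}N\,\oo^r_\e=\F(\widetilde X;\oo^r_\e)+O(r).
\]
Finally, $|H_{\widetilde X}-H_X|\leq C\min\{1,\lambda^3/|x-y|\}$ off the diagonal. Splitting at $|x-y|=\lambda$, we obtain
\[
|\F(\widetilde X;\oo_\e^r)-\F(X;\oo_\e^r)|\leq C\sup_x\int_{B(x;\lambda)}|\oo_\e^r|+C\lambda^2,
\]
which tends to zero by Lemma \ref{energy}(c). These estimates and Claim \ref{C1} prove the first assertion.

For the second, $j/N-K_\Omega[\oo_\e]=\nabla\theta/N$. Since $\|\theta\|_{L^1}\leq C\|j\|_{L^1}=O_*(1)$, we have $\theta-\theta^r\to0$ in distributions, and Claim \ref{C2} applies.

\begin{proof}[Proof of Claim \ref{C1}]
We begin by showing that the set
\[
Z=\{x\in\K':\ ||u(x)|-1|\geq\lambda\}
\]
is small. For $x_0\in\K'$ let $U(y)=u(x_0+\e y)$ on $B(0;2)$. The energy bound shows that $U$ is $O_*(1)$ in $H^1$, hence in $L^6$. Moreover,
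\[
\Delta U=-(1-|U|^2)U+\e^2f(x_0+\e\,\cdot),
\]
and the last term has $L^2$ norm at most $\e/\lambda\leq1$. So $U$ is $O_*(1)$ in $H^2(B(0;1))$, and therefore in $C^{1/2}(B(0;1))$. If $x_0\in Z$, then $||u|-1|\geq\lambda/2$ on a disk of radius $\e\lambda^2/O_*(1)$ about $x_0$. Thus $B(x_0;\e)$ carries potential energy at least $\lambda^6/O_*(1)$. A $2\e$-separated subset of $Z$ then has at most $O_*(\lambda^{-6})\leq\lambda^{-7}$ points. Consequently $Z$ is covered by at most $\lambda^{-7}$ disks of radius $2\e$.

Let $\rho=\lambda^{10}$, and let $Z'$ be the open $4\rho$-neighborhood of $Z$. Its projections $A_1$, $A_2$ on the coordinate axes have measure at most $10\lambda^3$. Define
\[
\Phi_l(s)=\int_0^s\mathbf 1_{\R\setminus A_l}(s')\,ds',\qquad\widetilde X(x)=X\big(t,\Phi_1(x_1),\Phi_2(x_2)\big).
\]
This field satisfies the stated bounds, and it is supported within $20\lambda^3$ of $\K$. Its gradient vanishes a.e. outside $Y=\supp\widetilde X\setminus Z'$. By \eqref{ids},
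\[
\Big|\int\nabla(X-\widetilde X):S\Big|=\Big|\int(X-\widetilde X)\cdot\la f,\nabla u\ra\Big|=O_*(\lambda^2).
\]
The cores have now disappeared from the problem, and it suffices to prove that
\begin{equation}\label{outside}
\int_Y|S-\Sigma(j^r)|=O_*(\lambda).
\end{equation}

Let $\zeta$ be a smooth cutoff with $0\leq\zeta\leq1$ and $|\nabla\zeta|\leq C/\rho$, equal to one within $\rho$ of $Y$ and supported within $2\rho$ of $Y$. On its support, $||u|-1|<\lambda$. The function $h=1-|u|^2$ satisfies $\|h\|_{L^2}=O_*(\e)$ and
\[
-\tfrac12\Delta h+\e^{-2}|u|^2h=|\nabla u|^2+\la u,f\ra.
\]
Multiplying by $\zeta h$ and integrating, we find
\[
\int\zeta\big(\tfrac12|\nabla h|^2+\e^{-2}|u|^2h^2\big)\leq O_*(\lambda)+O_*(\e/\lambda)+O_*(\e/\rho)=O_*(\lambda).
\]
Where $u\neq0$ we have $\la\partial_ku,\partial_lu\ra=\partial_k|u|\,\partial_l|u|+j_kj_l/|u|^2$. It follows that
\begin{equation}\label{modulus}
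\int_Y|S-\Sigma(j)|\leq C\int_Y\big(|\nabla h|^2+\e^{-2}h^2+\lambda|\nabla u|^2\big)=O_*(\lambda).
\end{equation}

To compare $j$ with $j^r$, set $w=\zeta j/|u|^2$ and $w'=w-\zeta j$. Then $\|w'\|_{L^2}=O_*(\lambda)$. The field $j/|u|^2$ is curl free where $u\neq0$, so
\[
\curl w=\nabla^\perp\zeta\cdot j/|u|^2,\qquad\dv(\zeta j)=\nabla\zeta\cdot j+\zeta\la iu,f\ra.
\]
Both are $O_*(1/\rho)$ in $L^2$. In Fourier variables,
\[
|\widehat w|\leq|\xi|^{-1}\big(|\widehat{\curl w}|+|\widehat{\dv(\zeta j)}|\big)+|\widehat{w'}|,\qquad|1-\widehat\eta(r\xi)|\leq C\min\{1,r|\xi|\}.
\]
Hence $\|w-w^r\|_{L^2}=O_*(r/\rho)+O_*(\lambda)=O_*(\lambda)$, and the same bound holds for $\zeta j$. On $Y$ we have $\zeta j=j$ and $(\zeta j)^r=j^r$. Therefore $\|j-j^r\|_{L^2(Y)}=O_*(\lambda)$, while $\|j\|_{L^2(Y)}=O_*(1)$. Together with \eqref{modulus}, this gives \eqref{outside}.
\end{proof}

\begin{proof}[Proof of Claim \ref{C2}]
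By \eqref{GL} and \eqref{ids},
\[
\Delta\theta=\frac{2N\alpha_\e}L\la iu,\partial_tu\ra-N\beta_\e\,\partial_t|u|^2.
\]
Since $\|u\|_{L^4}\leq C$, Lemma \ref{energy}(a) shows that the square of the norm of the first term in $L^2(0,\infty;L^{4/3})$ is $(N/L)\,o(NL)=o(N^2)$. The second term is small only on average. Let $\ell=\lambda^{40}$, and let $\bar\theta(t)$ be the mean of $\theta$ over $[t,t+\ell]$. The mean of the second term is $O_*(\e/\ell)$ in $L^2(\Omega)$, because $\|1-|u|^2\|_{L^2}=O_*(\e)$. Elliptic regularity and the embedding $W^{1,4/3}\subset L^4$ give
\[
\int_0^T\|\nabla\bar\theta\|^2_{L^4(\Omega)}\,dt=o(N^2).
\]

It remains to estimate $\theta-\bar\theta$. Since $\partial_tu$ vanishes on $\partial\Omega$, the last identity in \eqref{ids} implies
\[
\partial_t\theta=\la iu,\partial_tu\ra+2\Delta_0^{-1}\dv\la i\partial_tu,\nabla u\ra,
\]
where $\Delta_0$ is the Dirichlet Laplacian. The operator $\nabla\Delta_0^{-1}$ is bounded on $L^\infty$, so by duality $\Delta_0^{-1}\dv$ is bounded on $L^1$. Thus $\partial_t\theta$ is $O_*(1)$ in $L^2(0,\infty;L^1(\Omega))$, and
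\[
\|\nabla(\theta-\bar\theta)^r\|_{L^2(0,T;L^\infty(\K'))}=O_*(\ell r^{-3})=O_*(\lambda^7).\qedhere
\]
\end{proof}

With both claims established, Lemma \ref{stress} is proved.
\end{proof}

We close with an example in which the limit can be computed. The initial velocity is the circular vortex sheet used in \cite{CLNV}. For $\alpha>0$, equation \eqref{MF} has solutions that become bounded instantly \cite{LZ}. The example shows that the Ginzburg-Landau flow need not select them, so that measure-valued limits cannot be avoided in Theorem \ref{main}.

Let $\Omega$ be the unit disk in $\mathbb C$ and let $g(z)=z$. With $a=2^{-N}$, set
\[
u^0_\e(z)=W(z^N),\qquad W(w)=\min\Big\{\frac{|w-a|}{\e a},1\Big\}\,\frac{(w-a)(1-aw)}{|(w-a)(1-aw)|}.
\]
For $|w|=1$ we have $(w-a)(1-aw)=w|w-a|^2$, so $u_\e^0=g^N$ on $\partial\Omega$.

\begin{prop}\label{example}
Let $N\to\infty$, $N/L\to0$, $\log(1/\alpha_\e)=o(L)$ and $\alpha_\e\to\alpha$. Then the data $u^0_\e$ satisfy Assumption (B). For every $t\geq0$ with $\alpha t<3/4$, the whole sequence $\oo_\e(t)$ converges in $\mathcal D'(\Omega)$ to the uniform probability measure on the circle $|x|^2=\frac14+\alpha t$.
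\end{prop}

\begin{proof}
The map $z\mapsto z^N$ is holomorphic and $N$-to-one, so
\[
\frac12\int_\Omega|\nabla u^0_\e|^2=\frac N2\int_\Omega|\nabla W|^2\leq N\Big(\pi\log\frac1{\e a}+C\Big)=\pi NL+O(N^2).
\]
The set $\{|u^0_\e|<1\}$ is covered by $N$ disks of radius $C\e/N$ centered on $|z|=1/2$, and $\oo_\e(0)$ is supported in these disks. In particular the potential energy is bounded, and (B) holds.

Let $(\oo_t)$ be any limit given by Theorem \ref{main}. By uniqueness for \eqref{GL}, $u(t)$ is invariant under rotation by $2\pi/N$. Hence $\oo_t$ is rotation invariant in $\Omega$, and $\oo_0$ is the uniform measure on $|x|=1/2$.

Fix $t$, and consider the disks of total radius $\lambda^{40}$ from the proof of Lemma \ref{energy}. On a circle $|x|=s$ that avoids them, the degree of $u$ is $\sum_{|a_i|<s}d_i$. By symmetry it is a multiple of $N$. By \eqref{D} it lies between $-o(N)$ and $N+o(N)$. So it equals $0$ or $N$, and \eqref{jac} shows that $\oo_t(B(0;s))\in\{0,1\}$ for a.e. $s\in(0,1)$. Thus, in $\Omega$, the measure $\oo_t$ is either zero or the uniform probability measure on a circle of some radius $R(t)\in[0,1)$. By weak continuity, $R$ is defined and continuous until the first time it reaches $1$.

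Before that time, $K*\oo_t$ already has the required tangential trace on $\partial\Omega$, so $\int k(\cdot,y)\,d\oo_t(y)=0$. If $\va=|x|^2$ near the circle, then $X_\va=2\beta x^\perp-2\alpha x$ there, and $H_{X_\va}=\alpha$ on the support of $\oo_t\otimes\oo_t$. Identity \eqref{wk} gives $(R^2)'=\alpha$, that is, $R(t)^2=\frac14+\alpha t$. This limit does not depend on the subsequence, so the whole sequence converges.
\end{proof}

\end{document}
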